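# Maps to $\mathbb P^1$ with Prescribed Zeros and Poles in Arbitrary Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using degeneration to curves with rational components, together with a finiteness result that is insensitive to inseparability, we determine the irreducible components of the double ramification loci in $\mathcal M_{g,n}$ over every algebraically closed field. In particular, the Hurwitz space of covers of $\mathbb P^1$ with two prescribed fibers is irreducible once proper powers are excluded, whether the prescribed ramification is tame or wild. This solves the irreducibility problem for Hurwitz spaces with one or two special fibers in small characteristic, and extends Igusa's theorem on modular curves to every genus.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p\ge 0$. We place no restriction on $p$, and in particular allow $p=2$. Our subject is the following.

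**Question 1.1.** Fix $g\geq 1$ and a vector $a=(a_1,\dots,a_n)$ of nonzero integers with sum $0$. What are the irreducible components of the double ramification locus
$$\mathrm{DR}_g(a)=\Big\{(C,x_1,\dots,x_n)\in\mathcal M_{g,n}\ :\ \sum_i a_ix_i\sim 0\Big\}\,?$$

We write $d$ for the sum of the positive $a_i$. A point of $\mathrm{DR}_g(a)$ determines, up to a scalar, a map $f:C\to\mathbb P^1$ of degree $d$ with prescribed ramification over $0$ and $\infty$. The question thus asks for the components of a Hurwitz space with two special fibers. It is vacuous for $d=1$, so we assume $d\ge2$.

In characteristic $0$, such questions reduce to the braid group action on factorizations in $S_d$. After the classical work of Clebsch and Hurwitz on simple covers, one special fiber was treated by Kluitmann [Kl] and Natanzon [Na], and two by Wajnryb [Wa]. Fulton [Fu] proved irreducibility for simple covers when $p>d$, by a specialization argument which also applies to special fibers in that range. When $p\le d$ the method breaks down: separable maps can specialize to inseparable ones, and a wildly ramified cover is not determined up to finitely many choices by its branch points.

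Fulton's problem for $p\le d$ stayed open for over fifty years. Christ, He and Tyomkin announced a solution for simple covers in [CHT1] and give it in [CHT2], by way of Severi varieties. In genus one, Question 1.1 is answered by Igusa's theorem [Ig1, Ig2]. As far as we know, the general question has remained open for $g\geq2$ and $p\le d$, even for tame $a$.

Our method is to degenerate to a curve with rational components, to move from one such degeneration to another, and finally to reach a chain of elliptic curves. The moduli space is smooth at that chain, but may well be nonreduced at the intermediate curves. We pass through them using only a finiteness statement and the going-down theorem.

Several of the tools come from earlier work. The use of general point conditions to obtain a nondegenerate tropical curve is due to Mikhalkin [Mi], and was brought to characteristic $p$ by Tyomkin [Ty]. Proving irreducibility by tropical wall-crossing is the strategy of [CHT1]. Our toric charts are those of Holmes [Ho] (see also [MW]), and their cones are studied in [UZ]. We prove what we need from these sources directly.

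We need one definition to state the result.

**Definition 1.2.** A point of $\mathrm{DR}_g(a)$ is **primitive** if $f$ is not an $m$th power in $k(C)$ for any $m>1$. The primitive points form an open subset $\mathrm{DR}^\circ_g(a)$, the complement of the loci $\mathrm{DR}_g(a/q)$ for primes $q$ dividing $\gcd(a)$.

**Theorem 1.3.** *In every characteristic, for all $g\ge1$ and all $a$ with $d\ge 2$, the locus $\mathrm{DR}^\circ_g(a)$ is nonempty, smooth and irreducible, of dimension $2g-3+n$. Consequently, the irreducible components of $\mathrm{DR}_g(a)$ are the closures of the loci $\mathrm{DR}^\circ_g(a/m)$, where $m$ runs over the positive divisors of $\gcd(a)$ other than $d$.*

**Corollary 1.4.** *Let $g\geq1$ and $d\geq2$, and let $\mu,\nu$ be partitions of $d$, whose parts may be divisible by $p$. The following spaces of degree $d$ maps from smooth connected curves of genus $g$ to $\mathbb P^1$ are irreducible:*

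1. *maps with profile $\mu$ over $0$ and $\nu$ over $\infty$ that are not proper powers;*
2. *separable maps with profile $\nu$ over $\infty$;*
3. *all separable maps.*

**Remark 1.5.** Simple branching away from the special fibers is an open condition, so the corollary covers the Hurwitz spaces as usually defined. Part (3) recovers the theorem of Christ, He and Tyomkin. Note also that although the list of irreducible components in Theorem 1.3 does not depend on $p$, the way in which they meet does; see Example 8.2.

In Section 2 we describe the locus by means of the Abel–Jacobi section, and in Section 3 we settle genus one. Section 4 shows that every component has a suitable degeneration. Section 5 contains the finiteness result which lets us change this degeneration, and Section 6 carries out the resulting combinatorics. We prove Theorem 1.3 in Section 7, and give applications and further questions in Section 8.

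## 2. Translation to the Abel–Jacobi Section

We write $D=2g-3+n$, and $\overline Z$ for the closure in $\overline{\mathcal M}_{g,n}$ of a subset $Z$. In auxiliary statements we allow $g=0$, where $\mathrm{DR}_0(a)=\mathcal M_{0,n}$.

The Jacobians of curves of compact type form an abelian scheme over $\mathcal M^{ct}_{g,n}$. The section $\mathcal O(\sum a_ix_i)$ extends to a section $\alpha_a$ of this scheme, by twisting with components of the fibers (see for instance [GZ]). To describe it, let $C$ be of compact type, with components $C_j$. Give each node on $C_j$ the sum of the $a_i$ lying beyond that node. Together with the $a_i$ on $C_j$, this defines a vector $a^{(j)}$ with sum zero, and
$$\alpha_a(C)=\big(\alpha_{a^{(j)}}(C_j)\big)_j .$$
We have $\alpha_{ma}=m\alpha_a$. Let $\mathrm{DR}^{ct}_g(a)$ be the zero scheme of $\alpha_a$. At a point of this scheme, each $C_j$ carries a function $f_j$ whose divisor is given by $a^{(j)}$.

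**Lemma 2.1.** *Let $C\in \mathrm{DR}^{ct}_g(a)$, and suppose $df_j\ne0$ on every component of positive genus. Then $\mathrm{DR}^{ct}_g(a)$ is smooth of dimension $D$ at $C$, and $C$ lies in the closure of $\mathrm{DR}_g(a)$.*

*Proof.* Both claims follow if the restriction of $\alpha_a$ to the boundary stratum through $C$ is transverse to the zero section. By the product formula, we may assume that $C$ is smooth.

Consider the first-order deformation given by a cocycle $(\theta_{ij})$ in $T_C(-\sum x_i)$. The local trivializations of $\mathcal O(\sum a_ix_i)$ given by $f$ then differ by $1\pm\epsilon\,\theta_{ij}(f)/f$. Up to sign, the derivative of $\alpha_a$ is therefore the map on $H^1$ induced by
$$df/f:\ T_C\Big(-\sum x_i\Big)\longrightarrow\mathcal O_C .$$
A nonzero map of line bundles has torsion cokernel, so it is surjective on $H^1$. ∎

A function with $df=0$ is a $p$th power, so the lemma applies to every primitive point. Since $\mathrm{DR}_g(a)$ is the disjoint union of the locally closed subsets $\mathrm{DR}^\circ_g(a/m)$, we obtain:

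**Corollary 2.2.** *The locus $\mathrm{DR}^\circ_g(a)$ is smooth, and every irreducible component of $\mathrm{DR}_g(a)$ has dimension $D$.*

We will also need to know when primitivity survives specialization. In characteristic $0$, we count every abelian variety as ordinary.

**Lemma 2.3.** *Let $Z$ be a component of $\mathrm{DR}_g(a)$ whose general point is primitive, and let $C\in\overline Z$ be of compact type with ordinary Jacobian. Then $\alpha_{a/q}(C)\neq0$ for every prime $q$ dividing $\gcd(a)$.*

*Proof.* Choose a family over $k[[\pi]]$ with special fiber $C$ and with generic fiber a primitive point of $Z$. Then $\alpha_{a/q}$ is a nonzero $q$-torsion section of its Jacobian. If this section vanished at $C$, it would lie in the identity component of the $q$-torsion group scheme. That component is trivial for $q\neq p$, and is $\mu_p^g$ for $q=p$. In neither case does it have a nonzero $k[[\pi]]$-point. ∎

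## 3. The Case of Genus One

Here the answer comes from the following classical result.

**Theorem 3.1** (Igusa [Ig1, Ig2]; see also [KM, Chs. 10, 12]). *For every $N\ge1$, divisible by $p$ or not, the pairs $(A,P)$ consisting of an elliptic curve over $k$ and a point $P\in A(k)$ of exact order $N$ form an irreducible locus in the universal elliptic curve.*

**Proposition 3.2.** *For $d\geq2$, the locus $\mathrm{DR}^\circ_1(a)$ is nonempty and irreducible.*

*Proof.* Write $a=\delta b$ with $\delta=\gcd(a)$, and take $x_1$ as the origin of the curve $A$. Our locus is defined by requiring $\sum b_ix_i$ to have exact order $\delta$. Since $\gcd(b_2,\dots,b_n)=1$, a change of basis in $GL_{n-1}(\mathbb Z)$ identifies $\sum b_ix_i:A^{n-1}\to A$ with the first projection. Thus $\mathrm{DR}_1^\circ(a)$ is open in a family with fibers $A^{n-2}$ over the locus of Theorem 3.1. This family is irreducible.

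It remains to see that the $x_i$ can be distinct. If $n=2$, this holds because $\delta=d\ge2$. If $n\geq3$, a fiber could lie in the diagonal $x_i=x_j$ only if $b$ were proportional to $e_i-e_j$, whereas $b$ has no zero entry. ∎

**Notation 3.3.** For a divisor $m<d$ of $d$, let $X_m$ be the closure in $\mathcal M_{1,2}$ of the locus where $x_1-x_2$ has exact order $d/m$. The $X_m$ are the components of $\mathrm{DR}_1(d,-d)$.

## 4. Specialization to Curves with Rational Components

By an **arc** we mean a point with values in a finite extension $K$ of $k((\pi))$. We enlarge $K$ whenever convenient, and normalize its valuation by $\operatorname{val}(\pi)=1$. Every closed point in the closure of a locally closed set is the limit of an arc in that set.

An arc in $\mathrm{DR}_g(a)$ has a stable reduction. Let $\Gamma$ be its dual graph, with edge set $E$. We count the marked points (legs) among the half-edges, and write $x_h$ for the point corresponding to a half-edge $h$.

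For each vertex $v$, choose $\lambda_v\in K^*$ so that $f/\lambda_v$ reduces to a nonzero function $f_v$ on the component $C_v$. The **slope** of a half-edge $h$ at $v$ is $w_h=\operatorname{ord}_{x_h}f_v$.

Now let $e=\{h,\bar h\}$ join $v$ to $v'$. The model has a local equation $zz'=t_e$ at this node, with $z$ a coordinate on $C_v$. The **length** of $e$ is $\ell_e=\operatorname{val}(t_e)$. Since $f$ has no zeros or poles on the corresponding annulus, there is a unit $u$ of the complete local ring with
$$f=\lambda_v\,z^{w_h}u=\lambda_v\,t_e^{w_h}(z')^{-w_h}u. \tag{4.1}$$
In particular $w_{\bar h}=-w_h$, and $\operatorname{val}\lambda_{v'}-\operatorname{val}\lambda_v=w_h\ell_e$. We record these properties abstractly.

**Definition 4.1.** A **weighting** of $\Gamma$ assigns an integer $w_h$ to each half-edge, so that the $i$th leg receives $a_i$, the two halves of an edge receive opposite values, and the values at each vertex sum to zero.

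A vector $\ell\in\mathbb R^E_{\ge0}$ is **compatible** with $w$ if there is a real function $\rho$ on the vertices with $\rho(v')-\rho(v)=w_h\ell_e$ for every edge. The compatible vectors form a rational polyhedral cone $\sigma_w$. We call a vector **positive** if all its entries are positive.

**Lemma 4.2.** *A positive vector $\ell$ is compatible with at most one weighting, and this weighting satisfies $|w_h|\le d$.*

*Proof.* The difference $c$ of two such weightings is a $1$-cycle, and $(c_e\ell_e)_e$ is a coboundary. Pairing the two gives $\sum c_e^2\ell_e=0$, so $c=0$.

Orient each edge of nonzero slope so that its slope is positive. Then $\rho$ increases along these edges, so there is no directed cycle. Hence $w$ is a sum of $d$ directed paths from negative legs to positive legs. ∎

**Definition 4.3.** A **type** is a stable graph $\Gamma$ with all vertices of genus $0$, together with a weighting $w$, such that $\sigma_w$ contains a positive vector and no cycle consists entirely of edges of slope $0$. A component $Z$ of $\mathrm{DR}_g(a)$ **realizes** $(\Gamma,w)$ if some arc in $Z$ has dual graph $\Gamma$ and slopes $w$.

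The main result of this section is:

**Theorem 4.4.** *Every component $Z$ of $\mathrm{DR}_g(a)$ realizes some type.*

*Proof.* We add a second function, to obtain curves in $\mathbb G_m^2$, and then impose general point conditions.

Fix $N\ge2g+1$, and put $r=n+2N$ and $M=r+g-1$. Consider tuples $(C,x,f,\xi)$ with $(C,x)\in Z$, where $\xi$ is a function of degree $N$ whose zeros and poles are simple and distinct from the $x_i$, and where $f$ takes distinct values at the zeros of $\xi$. These tuples form an irreducible family of dimension
$$D+1+(2N-g+1)=M.$$
The map $(f,\xi)$ is birational onto its image, since a zero of $\xi$ is a reduced fiber of the induced map to $\mathbb P^1\times\mathbb P^1$. So each image curve comes from only finitely many tuples.

It follows that the image curves pass through $M$ general points of $\mathbb G_m^2$. Indeed, for $j<M$, those through $j$ general points form a positive-dimensional family, and so sweep out a dense subset.

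Any dense open subset of $(\mathbb G_m^2)^M$ contains arcs with arbitrarily prescribed integer valuations. Thus, given distinct $Q_1,\dots,Q_M\in\mathbb Z^2$, we can find a tuple over some $K$ and points $P_1,\dots,P_M\in C(K)$ with
$$\big(\operatorname{val}f(P_j),\operatorname{val}\xi(P_j)\big)=Q_j .$$
Take the stable reduction of $C$ marked by the $x_i$, the zeros and poles of $\xi$, and the $P_j$. Let $\Gamma$ be its graph, and $v_j$ the vertex carrying $P_j$. Let $u_h\in\mathbb Z^2$ be the pair of slopes of $f$ and $\xi$ along $h$.

Let $\Lambda$ be the vector space of maps $\varphi$ from the vertices to $\mathbb R^2$ such that $\varphi(v')-\varphi(v)\in\mathbb Ru_h$ for every edge. The valuations of $f$ and $\xi$ along the components define an element of $\Lambda$ with $\varphi(v_j)=Q_j$. By Lemma 4.2, there are only finitely many possibilities for $(\Gamma,u)$. Choosing $(Q_j)$ outside a finite union of proper subspaces, we may therefore assume that
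$$\Lambda\to(\mathbb R^2)^M,\qquad\varphi\mapsto(\varphi(v_j))_j$$
is surjective.

For $\varphi\in\Lambda$ and a half-edge $h$ at $v$, put $\mu_h(\varphi)=\det(u_h,\varphi(v))$. These numbers are opposite on the two halves of an edge, sum to zero at each vertex, and vanish on the legs $P_j$. Systems of real numbers with these three properties form a vector space $\Phi$ of dimension $b_1(\Gamma)+r-1\le M$. We have defined a linear map $\mu:\Lambda\to\Phi$.

Each $v_j$ is joined, by a possibly empty path of edges of slope $(0,0)$, to a vertex having a half-edge $h_j$ with $u_{h_j}\neq0$. Every $\varphi\in\Lambda$ is constant along this path, so
$$\mu_{h_j}(\varphi)=\det\big(u_{h_j},\varphi(v_j)\big).$$
By the surjectivity above, these $M$ linear forms on $\Lambda$ are independent. Hence $\mu$ has rank at least $M$. We conclude that $b_1(\Gamma)=g$, so that all vertices have genus $0$, and that $\mu$ is surjective.

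Suppose now that $f$ has slope $0$ along every edge of an oriented simple cycle $\gamma$. Write $u_h=(0,s_h)$ for the half-edges pointing along $\gamma$. Choose $\varphi$ so that $\mu(\varphi)$ is the unit flow around $\gamma$. The first coordinate of $\varphi$ is a constant $c$ on $\gamma$, so $-cs_h=1$ for each of these $h$. The $s_h$ are then all equal and nonzero. This is impossible, because the valuation of $\xi$ returns to its initial value around $\gamma$.

Finally, forget all markings except the $x_i$. This deletes legs and trees on which $f$ has slope $0$, and removes vertices of valence two. It changes neither the cycles nor the slopes of $f$ along them, so the result is a type realized by $Z$. ∎

## 5. Finiteness and Change of Type

Fix a component $Z$ of $\mathrm{DR}_g(a)$, a type $(\Gamma,w)$, and a stable curve $C_0$ with dual graph $\Gamma$. We first set up a chart in which to study the arcs with slopes $w$.

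Put $s=3g-3+n-|E|$. Choose an étale neighborhood $S$ of $C_0$ in $\overline{\mathcal M}_{g,n}$ and an étale map $S\to\mathbb A^E\times\mathbb A^s$ with the following properties:

- the only point over the origin is $C_0$;
- the coordinates $t_e$ on $\mathbb A^E$ give local equations $zz'=t_e$ for the nodes;
- the dual graph at any point of $S$ is obtained from $\Gamma$ by contracting the edges with $t_e\neq0$.

Orient the edges arbitrarily, and for $\gamma\in H_1(\Gamma,\mathbb Z)$ write $w\gamma=(w_e\gamma_e)_e\in\mathbb Z^E$. These vectors form a lattice $L$. It has rank $g$, because no cycle has slope zero throughout. The cone $\sigma_w=\mathbb R^E_{\geq0}\cap L^\perp$ spans $L^\perp$, and its relative interior consists of its positive vectors.

Let $U\to\mathbb A^E$ be the affine toric variety of $\sigma_w$. We can write $U=O\times U'$. Here $O$ is the closed orbit, a torus of dimension $g$ whose character lattice is the saturation of $L$. The factor $U'$ is a normal toric variety of dimension $|E|-g$, with a fixed point $o$.

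Put $T=S\times_{\mathbb A^E}U$. The map $T\to S$ is an isomorphism over the locus of smooth curves, and its set-theoretic fiber over $C_0$ is $O$. Let $Y\subset T$ be the closure of the preimage of $Z$. It has pure dimension $D$, and comes with a map
$$\phi:Y\longrightarrow U'\times\mathbb A^s$$
to a normal variety of the same dimension $D$.

**Lemma 5.1.** *With this notation:*

1. *$Y\cap O$ is nonempty if and only if some arc in $Z$ has reduction $C_0$ and slopes $w$.*
2. *$Y\cap O$ is finite.*
3. *Let $y\in Y\cap O$, and let $V\subset U'\times\mathbb A^s$ be an irreducible closed subset containing $(o,0)$. Then there is an irreducible closed subset $Y_V\subset Y$ which contains $y$, dominates $V$, and has the same dimension as $V$.*

*Proof.* An arc of smooth curves with reduction $C_0$ has its limit in $O$ exactly when its length vector lies in $\sigma_w$. By Lemma 4.2, this happens exactly when its slopes are $w$. This proves (1).

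For (2), fix on each $C_v\cong\mathbb P^1$ a function $f_v$ with divisor $\sum w_hx_h$. Let $\kappa_h$ be its leading coefficient at $x_h$ in the chosen local coordinate. Given $y\in Y\cap O$, take an arc in $Z$ with limit $y$. Its slopes are $w$, so we can choose the $\lambda_v$ such that $f/\lambda_v$ reduces to our fixed $f_v$.

By (4.1), the element $\lambda_vt_e^{w_h}/\lambda_{v'}$ is a unit with residue $\kappa_{\bar h}/\kappa_h$. When we multiply these relations around a cycle $\gamma$, the $\lambda_v$ cancel, and we find
$$t^{w\gamma}(y)=\prod_{h\in\gamma}\kappa_{\bar h}/\kappa_h .$$
The right side does not depend on $y$. Since $L$ has finite index in the character lattice of $O$, these equations have finitely many solutions.

For (3), the fiber of $\phi$ over $(o,0)$ is $Y\cap O$, so $\phi$ is quasi-finite near $y$. A component of $Y$ through $y$ then dominates the target, by dimension. The target is normal, so the claim follows from Zariski's main theorem and going-down. ∎

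**Remark 5.2.** If $p$ divides the index of $L$ in its saturation, the equations above define a nonreduced scheme. This happens, for instance, when $f_v$ is inseparable on all the components along a cycle. We use only that the set of solutions is finite.

We can now pass from one type to another. Whenever all slopes are nonzero, we orient each edge so that its slope is positive.

**Theorem 5.3.** *Suppose that $Z$ realizes the type $(\Gamma,w)$.*

1. *Let $F\subset E$ be a forest such that $\Gamma/F$ has no edge of slope $0$ and no directed cycle. Then $Z$ realizes $(\Gamma/F,w)$.*
2. *Let $(\Gamma',w')$ be a type which becomes $(\Gamma,w)$ on contracting a forest $F'$. Then $Z$ realizes $(\Gamma',w')$.*

*Proof.* Choose $C_0$ so that there is a point $y\in Y\cap O$.

(1) Choose a function on the vertices of $\Gamma/F$ that increases strictly along edges. It gives a vector in $\sigma_w$ with support exactly $E\setminus F$. Hence every vector in the relative interior of the face $\tau=\sigma_w\cap\{\ell|_F=0\}$ has this support.

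Apply Lemma 5.1(3), taking $V$ to be the product of $\mathbb A^s$ with the closure of the orbit of $\tau$ in $U'$. Consider an arc in $Z$ whose limit is a general point of $Y_V$. Its vector $(\operatorname{val}t_e)_e$ lies in the relative interior of $\tau$. So its graph is $\Gamma/F$, and its slopes are $w$ by Lemma 4.2.

(2) First apply Lemma 5.1(3) with $V=\{o\}\times\mathbb A^s$. We find that a general curve in the irreducible stratum $\prod_v\mathcal M_{0,n_v}$ of $\Gamma$ is the reduction of an arc in $Z$ with slopes $w$.

Now choose a curve $C_0'$ with graph $\Gamma'$, and a chart $S'$ at $C_0'$ as above. The edge set of $\Gamma'$ is $E'=E\sqcup F'$. Let $R\subset S'$ be the locus where exactly the $t_e$ with $e\in E$ vanish. After shrinking $S'$, it is irreducible, and it has $C_0'$ in its closure. It is étale over the stratum of $\Gamma$, so a dense set of its points are limits of arcs in $Z$ with slopes $w$.

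There are finitely many weightings $w''$ of $\Gamma'$ bounded by $d$. Choose a rational fan with support $\mathbb R_{\geq0}^{E'}$ in which each of the cones $\sigma_{w''}$ is a union of cones. Let $T'\to S'$ be the corresponding proper toric modification, and $Y'\subset T'$ the closure of the preimage of $Z$.

Since the fan is finite, it has a cone $\tau$ with the following property: among the arcs just found, those whose valuation vector lies in the relative interior of $\tau$ have limits dense in $R$. By properness, $Y'$ then has a point over $C_0'$ which lies over the closure of the orbit of $\tau$.

Take an arc in $Z$ with this point as its limit. It has reduction $C_0'$ and some slopes $w''$. Its length vector lies in the relative interior of a cone $\tau'\supset\tau$ of the fan. As this vector lies in $\sigma_{w''}$, our choice of fan gives $\tau\subset\tau'\subset\sigma_{w''}$.

But $\tau$ contains the length vector of an arc with graph $\Gamma$ and slopes $w$. Applying Lemma 4.2 on $\Gamma$, we see that $w''$ agrees with $w$ on $E$. Then $w''-w'$ is a cycle supported on the forest $F'$, so $w''=w'$. ∎

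The same chart also relates types to curves of compact type.

**Theorem 5.4.** *Let $(\Gamma,w)$ be a type, and $B$ a set of separating edges of nonzero slope. Let $(\Gamma_j,w)$ be the types, of genus $g_j$ and with legs $a^{(j)}$, obtained by cutting these edges. The following are equivalent:*

1. *$Z$ realizes $(\Gamma,w)$.*
2. *There are components $Z_j$ of $\mathrm{DR}_{g_j}(a^{(j)})$ realizing the $(\Gamma_j,w)$, such that $\overline Z$ contains all curves obtained by gluing members of the $Z_j$ along $B$.*

*Proof.* The edges in $B$ lie on no cycle. So $\sigma_w$ is the product of $\mathbb R_{\geq0}^B$ with the cones of the pieces, and we may write $U'=\mathbb A^B\times U''$. Over the open subset $S_B\subset S$ where $t_e\neq0$ for all $e\notin B$, the map $T\to S$ is an isomorphism. It identifies $Y$ there with the preimage of $\overline Z$.

Assume (1), and choose $y\in Y\cap O$. Apply Lemma 5.1(3) with $V=\{0\}\times U''\times\mathbb A^s$. The part of $Y_V$ over $S_B$ has dimension $D-|B|$. It consists of curves in $\overline Z$ whose nodes are exactly $B$. These curves lie in $\mathrm{DR}^{ct}_g(a)$, so we obtain a quasi-finite map to $\prod_j\mathrm{DR}_{g_j}(a^{(j)})$.

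By Corollary 2.2, this product has pure dimension
$$\sum_j(2g_j-3+n_j)=D-|B|,$$
where $n_j$ is the number of legs of $\Gamma_j$. The image is therefore dense in a product of components $Z_j$. An arc in this part of $Y_V$ with limit $y$ yields an arc in each $Z_j$, with graph $\Gamma_j$ and with lengths compatible with $w$. This gives (2).

Conversely, assume (2). Glue arcs of the given types in the $Z_j$, and take for $C_0$ the reduction of the glued curve. We obtain an arc in $S_B$ which lies over $\overline Z$, and hence an arc in $Y$. Its limit lies in $O$. Now (1) follows from Lemma 5.1(1). ∎

## 6. Some Combinatorics of Flows

**Definition 6.1.** A **flow** is a type with no edge of slope $0$. Equivalently, it is a weighted stable graph with vertices of genus $0$, nonzero slopes, and no directed cycle. Two flows are **equivalent** if they are joined by a sequence of flows in which each step contracts an edge or undoes such a contraction.

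Theorems 4.4 and 5.3 combine to give:

**Corollary 6.2.** *Every component of $\mathrm{DR}_g(a)$ realizes some flow, and realizes every flow equivalent to it.*

*Proof.* Take a type realized by the component. Its edges of slope $0$ form a forest. After contracting them, the function $\rho$ increases strictly along every edge, so Theorem 5.3(1) applies. The second claim is immediate from the two parts of Theorem 5.3. ∎

We regard negative legs as inputs and positive legs as outputs, and call $|w_h|$ the **weight** of $h$. At each vertex the total input equals the total output, and is at most $d$. For convenience we allow vertices of valence two, identifying a graph with the one obtained by removing them.

Our basic operation is a **slide**. Let $e$ be an edge from $u$ to $v$. Let $h$ be another input of $v$, which does not come from $u$ or from a vertex downstream of $u$. Detach $h$ from $v$, attach it to $u$, and add its weight to that of $e$.

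The result has no directed cycle. It is equivalent to the original flow, because both are contractions of the flow in which $h$ is attached to a new vertex in the middle of $e$. Dually, an output of $u$ other than $e$ can be slid forward to $v$, provided it does not lead to $v$ or to a vertex upstream of $v$.

**Notation 6.3.** For integers $0<c_i<d$, let $G(c_1,\dots,c_g)$ be the following flow. Its vertices are $v_0,\dots,v_g$. There are two edges from $v_{i-1}$ to $v_i$, of weights $c_i$ and $d-c_i$. All negative legs are at $v_0$, and all positive legs are at $v_g$.

**Proposition 6.4.** *Every flow is equivalent to some $G(c_1,\dots,c_g)$.*

*Proof.* A slide keeps the set of vertices fixed, and increases the sum over all vertices of the total input. This sum is bounded, so we may assume that no slide is possible.

Let $v$ have an incoming edge. Among the sources of the edges into $v$, choose one, $u$, with no other such source downstream of it. Any input of $v$ not coming from $u$ could be slid. So all inputs of $v$ are edges from $u$. Dually, if a vertex has an outgoing edge, then all its outputs are edges to a single vertex.

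The flow is therefore a chain of vertices joined by bundles of parallel edges, with the negative legs at the first vertex and the positive legs at the last. We contract each bundle consisting of a single edge.

Suppose a bundle from $u$ to $v$ has edges $e_1,\dots,e_j$ with $j\geq3$. Put a new vertex $v'$ in the middle of $e_1$. Slide the head of $e_2$ back to $v'$, and slide the tails of $e_3,\dots,e_j$ forward to $v'$. This replaces the bundle by one with two edges followed by one with $j-1$ edges. Repeating the process, we arrive at the required form. ∎

**Proposition 6.5.** *Suppose $g\geq2$ and $\gcd(a_1,\dots,a_n,c_1,\dots,c_g)=1$. Then $G(c_1,\dots,c_g)$ is equivalent to $G(1,\dots,1)$.*

*Proof.* We first check that the following operations on $(c_1,\dots,c_g)$ preserve the equivalence class:

- (a) replacing $c_i$ by $d-c_i$;
- (b) permuting the entries;
- (c) replacing $c_i$ by $c_i-c_j$, if $c_i>c_j$;
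- (d) replacing $c_i$ by $c_i-|a_j|$, if $c_i>|a_j|$.

Operation (a) does not change the graph.

For (b) and (c), apply the last step of the preceding proof to a bundle of three edges, with weights $x,y,z$ summing to $d$. It produces two consecutive bundles with entries $(x,z)$. Since we may order the three edges as we like, we can replace $(x,z)$ by any ordered pair taken from $x,y,z$.

In particular, we can exchange adjacent entries whose sum is less than $d$. If their sum exceeds $d$, we first apply (a) to both. If it equals $d$, the two bundles are the same. This gives (b). Taking $(x,y,z)=(d-c_i,\ c_i-c_j,\ c_j)$ then gives (c).

For (d), suppose $a_j>0$; the other case is dual. By (b) we may take $i=g$. Consider the flow obtained by moving the $j$th leg to $v_{g-1}$ and giving the last two edges the weights $c_g-a_j$ and $d-c_g$. Sliding this leg forward along one edge gives last entry $c_g$. Sliding it along the other gives last entry $c_g-a_j$.

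Now consider all tuples obtainable from the given one by (a)–(d). These operations preserve $\gcd(a_1,\dots,a_n,c_1,\dots,c_g)$. By the Euclidean algorithm, each tuple can be turned into the constant tuple whose value is the gcd of its entries. Let $c$ be the least value of an obtainable constant tuple.

The tuple $(d-c,c,\dots,c)$ is obtainable. Since $g\ge2$, minimality gives $c\mid d$, and in particular $c\le d-c$. We claim that $c\mid a_j$ for all $j$.

- If $|a_j|<d-c$, this follows from minimality applied to $(d-c-|a_j|,c,\dots,c)$.
- If $|a_j|=d-c$, it is clear.
- If $|a_j|>d-c$, any other leg of the same sign has weight less than $c$. By the first case that weight would be divisible by $c$. So there is no such leg, and $|a_j|=d$.

Hence $c=\gcd(a_1,\dots,a_n,c)=1$. ∎

## 7. The Degeneration Argument

For $0<c<d$, let $H(c)$ be the genus one type with legs $(d,-d)$ whose two vertices are joined by edges of weights $c$ and $d-c$.

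**Lemma 7.1.** *The component $X_m$ realizes $H(m)$, and contains ordinary elliptic curves. If it realizes $H(c)$, then $m\mid c$.*

*Proof.* On the Tate curve $K^*/\pi^{(d/m)\mathbb Z}$, the points $1$ and $\pi$ differ by a point of exact order $d/m$. They therefore define an arc in $X_m$. Its graph has two edges, of lengths $1$ and $d/m-1$, and the compatible weights are $d-m$ and $m$. The $j$-invariant of this arc is nonconstant, so a general point of $X_m$ is ordinary.

Finally, on any arc in $X_m$ the function $f$ is an $m$th power, so all its slopes are divisible by $m$. ∎

We now form a flow $\widehat G(c_1,\dots,c_g)$ by joining $H(c_1),\dots,H(c_g)$ in a chain, with edges of weight $d$. If there are several negative legs, we put them on an additional vertex at the beginning of the chain, joined to it by an edge of weight $d$. We treat the positive legs in the same way at the end. Contracting the edges of weight $d$ gives $G(c_1,\dots,c_g)$, so the two flows are equivalent.

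Similarly, let $\Delta(m_1,\dots,m_g)\subset\mathcal M^{ct}_{g,n}$ be the locus of chains of elliptic curves whose $i$th member lies in $X_{m_i}$. Here a rational component is added at either end whenever there are several legs of the corresponding sign. This locus is irreducible.

*Proof of Theorem 1.3.* Smoothness and the dimension are given by Corollary 2.2, and the case $g=1$ is Proposition 3.2. Assume $g\geq2$.

Let $C_*$ be a general point of $\Delta(1,\dots,1)$. The function on each of its elliptic components is primitive, and hence has nonzero differential. By Lemma 2.1, exactly one component $Z_*$ of $\mathrm{DR}_g(a)$ has $C_*$ in its closure. For each prime $q$ dividing $\gcd(a)$ we have $\alpha_{a/q}(C_*)\neq0$. So the general point of $Z_*$ is primitive, and $\mathrm{DR}^\circ_g(a)$ is nonempty.

Now let $Z$ be any component whose general point is primitive. We show that $Z=Z_*$.

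By Corollary 6.2 and Proposition 6.4, $Z$ realizes some $\widehat G(c_1,\dots,c_g)$. Applying Theorem 5.4 to the edges of weight $d$, we find that $\overline Z$ contains some $\Delta(m_1,\dots,m_g)$.

We claim that
$$\gcd(a_1,\dots,a_n,m_1,\dots,m_g)=1.$$
If a prime $q$ divided all these numbers, then $\alpha_{a/q}$ would vanish on $\Delta(m_1,\dots,m_g)$. A general point of this locus has ordinary Jacobian by Lemma 7.1, so this would contradict Lemma 2.3.

By Lemma 7.1 and the converse direction of Theorem 5.4, $Z$ realizes $\widehat G(m_1,\dots,m_g)$. By the claim, Proposition 6.5 and Corollary 6.2, it then realizes $\widehat G(1,\dots,1)$.

Applying Theorem 5.4 once more, we see that $\overline Z$ contains some $\Delta(m_1',\dots,m_g')$ in which each $X_{m_i'}$ realizes $H(1)$. Lemma 7.1 forces $m_i'=1$ for all $i$. Thus $C_*\in\overline Z$, and $Z=Z_*$.

This proves that $\mathrm{DR}^\circ_g(a)$ is irreducible. For the last assertion, $\mathrm{DR}_g(a)$ is the disjoint union of the loci $\mathrm{DR}_g^\circ(a/m)$. Each of these is irreducible of dimension $D$, except that the one with $m=d$, if it occurs, is empty. ∎

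*Proof of Corollary 1.4.* The space in (1) is the image of the $\mathbb G_m$-torsor of functions $f$ over $\mathrm{DR}^\circ_g(\mu,-\nu)$, so it is irreducible.

A map with a reduced fiber is separable and is not a proper power when that fiber lies over $0$. Conversely, a general fiber of a separable map is reduced. So the space in (2) is swept out from the space in (1) with $\mu=(1^d)$ by the translations of $\mathbb A^1$. In the same way, the space in (3) is swept out from the one with $\mu=\nu=(1^d)$ by $PGL_2$. Both groups are connected. ∎

## 8. Examples and Further Questions

We first apply the theorem to the Weierstrass loci, whose irreducibility in characteristic $0$ goes back to Arbarello [Ar].

**Corollary 8.1.** *For $2\le d\le g$, the locus*
$$W_{g,d}=\{(C,x)\in\mathcal M_{g,1}: h^0(\mathcal O_C(dx))\geq2\}$$
*is irreducible of dimension $2g-3+d$ in every characteristic. In particular, the Weierstrass divisor $W_{g,g}$ is irreducible.*

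*Proof.* This is the locus where $H^0(\omega_C)\to\omega_C|_{dx}$ has rank less than $d$. So each of its components has dimension at least $2g-3+d$.

Given a point of $W_{g,d}$, let $f$ be a nonconstant function with a pole only at $x$, of least possible order $e\le d$. By minimality, $f$ is not a $p$th power, so $f-c$ has simple zeros for general $c$. Hence the point lies in the image of $\mathrm{DR}_g(1^e,-e)$, and has a positive-dimensional fiber. By Corollary 2.2, the points with a given $e$ form a set of dimension at most $2g-3+e$.

The points with $e=d$ are therefore dense in $W_{g,d}$. It follows that $W_{g,d}$ is the closure of the image of $\mathrm{DR}_g(1^d,-d)$, which is irreducible by Theorem 1.3. ∎

**Example 8.2.** Let $p$ be odd, $g=1$ and $a=(2p,-2p)$. There are three irreducible components, on which $x_1-x_2$ generically has order $2$, $p$ and $2p$. For the same vector $a$ in characteristic $0$, they are disjoint. In characteristic $p$, a point of order $2p$ specializes to a point of order $2$ on a supersingular curve, so the first and third components meet. This also shows that the ordinarity hypothesis in Lemma 2.3 cannot be dropped.

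Our proof of Lemma 5.1 depends on the fact that a function on a rational curve, separable or not, is determined up to a scalar by its divisor. There is no such rigidity for inseparable maps when three fibers are prescribed, or when the target has higher genus. The argument leaves the following open.

**Question 8.3.** Prescribe three or more tame fibers. When $p\le d$, is the space of covers with monodromy group $S_d$ irreducible once there are enough additional simple branch points?

**Question 8.4.** Fix a target curve of positive genus in odd characteristic $p\le d$. Is the space of its simple covers with monodromy group $S_d$ irreducible when the number of branch points is large?
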